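# STABILITY FOR HOLOMORPHIC SPHERES IN RATIONALLY CONNECTED MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Cohen, Jones and Segal asked when the space of based holomorphic spheres in $X$, stabilized by gluing, has the homotopy type of $\Omega^2X$. Assuming that an evaluation map is a quasifibration, they showed that this happens exactly when the flow category of the symplectic action realizes the $\mathbb Z$-cover $\tilde LX$ of the free loop space. We answer their question for simply connected projective manifolds. The stability property and the quasifibration property are each equivalent to rational connectedness, and when they hold the flow category does realize $\tilde LX$. In particular, all three statements hold for every Fano manifold.

## INTRODUCTION

Let $X$ be a simply connected complex projective manifold of positive dimension, with an integral Kähler form $\omega$ and a base point $x_0$. Let $Hol_{x_0}(\mathbb P^1,X)\subset\Omega^2X$ be the space of holomorphic maps $f$ with $f(0)=x_0$.

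Segal [20] proved that for $X=\mathbb P^n$ this inclusion becomes an equivalence as the degree grows. His theorem was extended to Grassmannians and flag manifolds [17], [12], [1], to toric varieties [14], and to certain varieties on which a solvable group has a dense orbit [2]. More recently, homological versions were proved for del Pezzo surfaces of degrees five and four [6], [5], and there are related results for hypersurfaces of low degree [3]. See [21] for a survey. These proofs depend on explicit descriptions of the maps into the given target.

Cohen, Jones and Segal [4] set up the problem for a general target. They fix a chain of holomorphic spheres $\gamma$ from $x_0$ to itself, and define $Hol^+$ to be the homotopy colimit, under concatenation with $\gamma$, of the space of chains starting at $x_0$. It comes with a comparison map and an evaluation at the free end,
$$j:Hol^+\to\Omega^2X,\qquad E:Hol^+\to X .$$
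The choice of $\gamma$ matters. If $X=\mathbb P^1\times\mathbb P^1$ and $\gamma$ lies in one factor, then $j$ is not onto on components. We therefore use the following definition.

**Definition 1.** $X$ has the *stability property* if for every $x_0$ there is a $\gamma$ for which $j$ is a weak homotopy equivalence. It has the *quasifibration property* if for every $x_0$ there is a $\gamma$ for which $E$ is a quasifibration.

Let $\mathcal C_\alpha$ be the flow category of the symplectic action on the $\mathbb Z$-cover $\tilde LX$ of the free loop space. The main theorem of [4] assumes the quasifibration property and a positivity condition on $c_1(X)$. It concludes that stability holds if and only if the natural map $\phi:B\mathcal C_\alpha\to\tilde LX$ is an equivalence. Its authors conjectured that the two properties above are equivalent, and that the quasifibration property forces $\phi$ to be an equivalence. They treated the case of homogeneous spaces. We prove both conjectures for projective manifolds, with no positivity condition, and identify the manifolds concerned.

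**Theorem 1.** *The following are equivalent.*

1. *$X$ is rationally connected.*
2. *$X$ has the quasifibration property.*
3. *$X$ has the stability property.*

*When they hold, the same $\gamma$ serves in* 2 *and* 3, *and $\phi:B\mathcal C_\alpha\to\tilde LX$ is a weak homotopy equivalence.*

There is also a statement for unbroken spheres. A point is *very general* if it lies outside a certain countable union of proper subvarieties.

**Theorem 2.** *Let $X$ be rationally connected and $x_0$ very general. Gluing with $\gamma$ defines a self-map of $Hol_{x_0}(\mathbb P^1,X)$, and its homotopy colimit satisfies*
$$\varinjlim Hol_{x_0}(\mathbb P^1,X)\simeq\Omega^2X .$$
*For arbitrary $x_0$ the same is true of the open subspace of very free spheres.*

Fano manifolds are rationally connected [18, V.2.13]. So the theorems cover, for example, all del Pezzo surfaces and all smooth hypersurfaces of degree at most $n$ in $\mathbb P^n$. They have two limitations. Non-integrable almost complex structures, which [4] allows, are not treated. Also, as in [4], the results concern the stable limit. They give no range of dimensions in a fixed degree, as [20], [1], [6] and [5] do for their targets.

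The analytic part of the proof makes a smooth map holomorphic by grafting on many small spheres. This idea comes from Taubes [22] and Donaldson [7], and Gournay [11] applied it to general targets. Du, Guo and Xie [8] proved Runge approximation for maps from curves to rationally connected manifolds, using spheres with prescribed first jets and a fixed $\bar\partial$-operator. Section 4 uses the same two ingredients. Surjectivity of $j$ on components implies the integral Hodge conjecture for one-cycles on $X$. That consequence is already known [15], [24], and Lawson homology of one-cycles is studied in [15], [25].

To determine the homotopy type of the space of maps, two further difficulties must be overcome. The grafted spheres have to be chosen continuously in families of any dimension, although evaluation on very free spheres is only a submersion. And $Hol^+$ contains chains with obstructed deformations, which have to be removed in families.

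Section 1 describes the spaces we use. Section 2 deduces the theorems from four propositions. The first, a lifting property, is proved in section 3. Section 4 gives the grafting construction, and section 5 uses it to prove the other three.

## 1. Chains and trees of holomorphic spheres

A *sphere* is a holomorphic map $f:\mathbb P^1\to X$. It is *free* if all line bundle summands of $f^*TX$ have degree $\ge0$, and *very free* if they have degree $\geq 1$. Let $\mathcal R$ be the space of very free spheres, and $\mathcal R_0$ the subspace where $f(0)=x_0$. We use these facts from [18, II.3 and IV.3].

- $\mathcal R$ is a countable disjoint union of smooth quasi-projective varieties. The maps $f\mapsto(f(0),f(\infty))\in X\times X$ and $f\mapsto f'(0)\in TX$ are submersions on it.
- Every sphere through a very general point is free.
- If any two points of $X$ are joined by a chain of spheres, then $X$ is rationally connected. In that case any two points are $f(0)$ and $f(\infty)$ for some $f\in\mathcal R$.

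A *chain* is a possibly empty sequence $f_1*\cdots*f_k$ of nonconstant spheres with $f_i(\infty)=f_{i+1}(0)$. As in [4], it is regarded as a piecewise flow line: the circles $|z|=\text{const}$ trace a path in $LX$, which is parametrized by the area swept out. Thus each $f_i$ matters only up to $z\mapsto\lambda z$ with $\lambda>0$, and breaks occur only at integer levels of area. We take $LX$ to consist of continuous loops, which does not change its homotopy type.

Chains carry the topology of uniform convergence of these paths. By Gromov compactness this is the usual topology of convergence to broken trajectories. Indeed, a bubble forming off the chain would make the limiting path stationary on an interval of levels, which is impossible for a chain.

Write $\overline{Hol}$ for the space of chains starting at $x_0$. It lies in the space $\mathcal M$ of Moore paths in $LX$ from the constant loop $x_0$ to an arbitrary constant loop. The end point map $E:\mathcal M\to X$ is a fibration, and $\mathcal M\simeq\Omega^2X$ over $X$. Let $Hol^+$ and $\mathcal M^+$ be the mapping telescopes of $c\mapsto\gamma*c$ on these two spaces. On $\mathcal M$ this map is a homotopy equivalence over $X$. Hence $\mathcal M^+\simeq\Omega^2X$, and $j$ is the inclusion $Hol^+\to\mathcal M^+$.

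Let $\mathcal P$ be the category of Moore paths in $\tilde LX$. The objects of $\mathcal C_\alpha\subset\mathcal P$ are the lifts $X\times\mathbb Z$ of the constant loops, and its morphisms are the lifts of chains. The map $\phi$ is $B\mathcal C_\alpha\to B\mathcal P\simeq\tilde LX$.

**Definition 2.** A chain is *regular* if all its spheres are free and at least one is very free. Regular chains starting at $x_0$ form a subspace $Reg\subset\overline{Hol}$.

A *tree* is a genus zero stable map to $X$ with one marked point, its *root*, such that all components are free and at least one is very free. It is equipped with a real ray in the tangent line at the root, and at each node with a real ray in the tensor product of the two tangent lines. Let $\mathcal V$ be the space of isomorphism classes of trees, and $e:\mathcal V\to X$ the value at the root. Write $\mathcal V_x=e^{-1}(x)$.

The rays are the decorations of [16]: the ray at a node records the argument of its smoothing parameter. A very free sphere is regarded as a tree rooted at $0$, with the positive real direction.

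**Lemma 3.** *The maps $\mathcal R\to\mathcal V$ and $\mathcal R_0\to Reg$ are homotopy equivalences over $X$, with respect to $e$ and $E$ respectively. Given a finite polyhedron $A$ and a map $A\to X$, restriction to a subpolyhedron is a Serre fibration on spaces of lifts to $\mathcal V$, and on spaces of lifts to $\mathcal R$.*

*Proof.* For a tree $f:C\to X$ with root $p$, induction on the components gives $H^1(C,f^*TX(-p))=0$. So its deformation space is smooth, and the root value and the smoothing parameters of the nodes are part of a coordinate system (see [9]). Adding rays means taking polar coordinates in each smoothing parameter and passing to a circle bundle. It also removes automorphisms, because a Möbius transformation of finite order fixing a point and a ray there is trivial.

Thus $\mathcal V$ is a manifold with corners, locally of the form $U\times[0,1)^a\times\mathbb R^b$ over $U\subset X$. Flowing along an inward vector field tangent to the fibres shows that $\mathcal V$ is equivalent over $X$ to its interior. The map from $\mathcal R$ to the interior is a principal bundle with contractible group $\mathbb C\rtimes\mathbb R_{>0}$.

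The same argument applies to $Reg$. A regular chain with ends $p,q$ has $H^1(C,f^*TX(-p-q))=0$, its rays are given by the real axes, and the group is $\mathbb R_{>0}$.

Finally, the local product form shows that a lift given on a subpolyhedron extends to a neighbourhood. Cutting off the homotopy parameter in such a neighbourhood gives the homotopy lifting property. □

## 2. Proof of theorems 1 and 2

From now on $X$ is rationally connected, except where we prove the converse implications of theorem 1. The choice of $\gamma$ comes from the following lifting property.

**Proposition 4.** *There is a sphere $\beta\in\mathcal R_0$ with the following property. Let $K$ be a finite polyhedron, and let $h:K\times I\to X$ equal $x_0$ on $K\times0$. Then there are $N\ge1$ and a continuous map $b:K\times I\to\mathcal R$ with $e\circ b=h$, whose value on $K\times0$ is the sphere $t\mapsto\beta(t^N)$.*

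We set
$$\gamma(z)=\beta\left(\frac z{z^2-1}\right),$$
and write $\gamma^n$ for its $n$-fold concatenation. The rational functions $r$ of degree $2n>0$ with $r(0)=r(\infty)=0$ form a connected space. Applying lemma 3 with target $\mathbb P^1$ and composing with $\beta$, we obtain for each such $r$ a path

(2.1) $$\beta\circ r\simeq\gamma^n$$

of regular chains from $x_0$ to $x_0$.

Let $K$ be a finite polyhedron and $y:K\to X$ a map. For $Z=Reg$, $\overline{Hol}$ or $\mathcal M$, let $[K,Z]_y$ be the set of lifts of $y$ through $E$, up to homotopy through lifts.

**Proposition 5.** *If $u\in[K,\mathcal M]_y$, then $\gamma^n*u$ comes from $[K,Reg]_y$ for some $n\geq1$.*

**Proposition 6.** *If $f_0,f_1\in[K,Reg]_y$ agree in $[K,\mathcal M]_y$, then $\gamma^n*f_0=\gamma^n*f_1$ in $[K,Reg]_y$ for some $n$.*

**Proposition 7.** *If $c\in[K,\overline{Hol}]_y$, then $\gamma^n*c$ comes from $[K,Reg]_y$ for some $n$.*

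These give a form of stability that survives any base change.

**Theorem 8.** *For every space $T$ over $X$, the map $T\times_XHol^+\to T\times_X\mathcal M^+$ is a weak equivalence. The same holds with $Hol^+$ replaced by the telescope $Reg^+$ of $Reg$.*

*Proof.* Consider the colimits under $\gamma*$,
$$\varinjlim[K,Reg]_y\to\varinjlim[K,\overline{Hol}]_y\to\varinjlim[K,\mathcal M]_y .$$
The composite is bijective by propositions 5 and 6, and the first map is onto by proposition 7. So both maps are bijective. We continue with $Hol^+$, the argument for $Reg^+$ being identical.

Let $\Gamma(K)$ and $\Gamma'(K)$ be the spaces of lifts of $y$ to $Hol^+$ and $\mathcal M^+$. Replacing $K$ by $K'\times K$, we see that $\Gamma(K)\to\Gamma'(K)$ is bijective on free homotopy classes of maps from any finite polyhedron $K'$. In particular it is bijective on components and injective on homotopy groups.

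The space $\Gamma'(K)$ is weakly equivalent to a space of paths with fixed ends in $Map(K,LX)$, so its fundamental groups are abelian. Our map is therefore onto on $\pi_1$. It is then onto on every $\pi_n$, since free homotopy classes are orbits of $\pi_1$. Thus $\Gamma(K)\to\Gamma'(K)$ is a weak equivalence.

Now take a map $D^n\to T\times_X\mathcal M^+$ whose boundary lies in $T\times_XHol^+$. We may assume it is radially constant on a collar. Let $y:D^n\to X$ be its projection. Reparametrizing the collar shows that $\Gamma(D^n)\to\Gamma(S^{n-1})$ and $\Gamma'(D^n)\to\Gamma'(S^{n-1})$ are Serre fibrations. Their fibres are therefore weakly equivalent. So the disc can be deformed into $T\times_XHol^+$, keeping its boundary and its $T$-coordinate fixed. □

*Proof of theorem 1.* Suppose $X$ is rationally connected. Theorem 8 with $T=X$ shows that $j$ is a weak equivalence. Next take for $T$ a point $x$, and then the space of paths ending at $x$. Since $\mathcal M\to X$ is a fibration, the fibre of $E:Hol^+\to X$ maps by a weak equivalence to the homotopy fibre. So $E$ is a quasifibration.

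We turn to $\phi$, and use fat realizations. This is harmless because the identities are open and closed among the morphisms of $\mathcal C_\alpha$. Choose lifts $o_0,o_1,\dots$ of $x_0$ such that $\gamma$ is a morphism $o_{i+1}\to o_i$. Let $M$ and $M'$ be the telescopes of $\mathcal C_\alpha(o_i,-)$ and $\mathcal P(o_i,-)$. Then $M=Hol^+$, and the part of $M'$ over $X\times\mathbb Z$ is $\mathcal M^+$. Form the simplicial Borel constructions as in [4, §2]:
$$\begin{array}{ccccc}
B(M,\mathcal C_\alpha)&\to&B(M',\mathcal C_\alpha)&\to&B(M',\mathcal P)\\
&&\downarrow&&\downarrow\\
&&B\mathcal C_\alpha&\to&B\mathcal P .
\end{array}$$
The first arrow is a weak equivalence in each simplicial degree, by theorem 8 with $T$ a space of composable morphisms. The two outer spaces in the top row are weakly contractible, since they are telescopes of classifying spaces of under-categories.

The square is homotopy cartesian. For this we use [19, Proposition 1.6]: if every simplicial operator gives a homotopy cartesian square for a map $A'\to A$ of simplicial spaces, then $\|A'\|\to\|A\|$ has the same homotopy fibres as $A'_0\to A_0$. It applies to both vertical maps at each stage of the telescope, because $\mathcal P(o_i,-)\to\tilde LX$ is a fibration and paths act on its fibres by equivalences.

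Hence $\phi$ has weakly contractible homotopy fibre over the component of $o_0$. Deck transformations act transitively on the components of $\tilde LX$, so $\phi$ is a weak equivalence.

Conversely, suppose $E$ is a quasifibration for even one choice of $x_0$ and $\gamma$. Then $E$ is onto. So any two points are joined by a chain, and $X$ is rationally connected.

Finally, suppose $X$ is not rationally connected. Its maximal rationally connected fibration [18, IV.5] is a proper surjection $\pi:X^0\to Z$, defined on a dense Zariski open set, with $\dim Z>0$. Every rational curve meeting a very general fibre $F$ lies in $F$. Take $x_0\in F$, so that all chains from $x_0$ lie in $F$. Choose a nonzero effective divisor in $Z$ missing $\pi(x_0)$, and let $H\subset X$ be the closure of its preimage. Then $H$ misses $F$. Its class is nonzero in $H^2(X;\mathbb Q)$, but vanishes on the image of
$$\pi_0Hol^+\to\pi_2X=H_2(X;\mathbb Z).$$
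So $j$ is not onto on components, for any $\gamma$. □

*Proof of theorem 2.* If $f$ is a free sphere with $f(0)=x_0$, then $\gamma*f\in Reg$. The gluing map is $\gamma*$ followed by the smoothing map $Reg\to\mathcal R_0$, a homotopy inverse provided by lemma 3. Its telescope on $\mathcal R_0$ is equivalent to $Reg^+$, and so is weakly equivalent to $\Omega^2X$ by theorem 8. That telescope and $\Omega^2X$ have CW homotopy type, so they are homotopy equivalent.

If $x_0$ is very general, all based spheres are free. The gluing map is then defined on all of $Hol_{x_0}(\mathbb P^1,X)$ and takes values in $\mathcal R_0$. So the two telescopes are equivalent. □

## 3. Lifting homotopies to very free spheres

In this section we prove proposition 4.

Two trees with the same root value have a *sum*. It is formed by attaching them at $0$ and $1$ to a constant sphere rooted at $\infty$, with rays given by the real axis. Using arbitrary configurations of attaching points and their degenerations, we get a fibrewise action on $\mathcal V$ of the Fulton–MacPherson operad of the plane. This is an $E_2$-operad.

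For a finite polyhedron $A$ over $X$, let $\Gamma(A)$ now denote the space of lifts to $\mathcal V$. Its fundamental groupoid is braided monoidal, without unit, and restriction to subpolyhedra preserves this structure. We denote the braiding by $\tau$, suppress associativity isomorphisms, and write $\simeq$ for equality in the commutative semigroup $\pi_0\Gamma(A)$. We say that $s$ *divides* $b$ if $b\simeq s+c$ for some $c$.

For $\theta\in\mathcal R$ and a tree $c$ rooted at $\theta(\infty)$, let $\theta\cdot c$ be the tree obtained by attaching $c$ to $\theta$ at $\infty$. Put $\bar\theta(z)=\theta(1/z)$.

**Lemma 9.** *Let $s,c\in\Gamma(A)$, and let $\theta:A\to\mathcal R$ be a lift of the same map $A\to X$.*

1. *There is an automorphism $\rho$ of $s$ with $\tau_{s,s}=1_s+\rho$.*
2. *$\theta\cdot(\bar\theta\cdot c)\simeq2\theta+c$.*

*Proof.* By lemma 3 we may assume that $s$ takes values in $\mathcal R$. Composition with $s$ then maps trees in $\mathbb P^1$ rooted at $0$ to $\Gamma(A)$, preserving the operad action. So for the first part it suffices to treat the identity map of $\mathbb P^1$.

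The trees of degree $d$ in $\mathbb P^1$ rooted at $0$ form a space equivalent to $Rat_d$, the space of based rational functions. By [20, Proposition 1.1], $Rat_d\to\Omega^2_dS^2$ is bijective on $\pi_i$ for $i<d$ and onto for $i=d$. Adding the identity map corresponds to loop sum, so it gives a surjection $\pi_1Rat_1\to\pi_1Rat_2$. This proves the first part.

For the second, consider the connected family of maps $z/(a_1z^2+a_0)$, with $a_0,a_1\in\mathbb C^*$, marked at $0$ and $\infty$. Compose them with $\theta$ and attach $c$ at $\infty$. As $\epsilon\to0$, the map $z/(\epsilon z^2+1)$ degenerates to the identity followed by $1/z$. This gives $\theta\cdot(\bar\theta\cdot c)$. The map $\epsilon z/(z^2-1)$ degenerates to a constant sphere carrying two spheres of degree one. After moving the attaching points and rotating the rays, this gives $2\theta+c$. All these paths are chosen independently of the point of $A$. □

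**Lemma 10.** *Let $s,b\in\Gamma(A)$. If $s(a)$ divides a multiple of $b(a)$ for each point $a\in A$, then $s$ divides a multiple of $b$.*

*Proof.* Lifts extend from subpolyhedra to neighbourhoods, so a relation $Nb(a)\simeq s(a)+c$ extends to a neighbourhood of $a$. After subdividing $A$, the conclusion holds on each simplex. By induction it is enough to show that if $A=A_1\cup A_2$ and $s$ divides $b$ on both subpolyhedra, then $s$ divides $2b$ on $A$.

Choose paths $\alpha_i:s+c_i\to b$ in $\Gamma(A_i)$. Over $A_1$ and $A_2$ respectively, put
$$\psi_1=\alpha_1+1_b:\ s+c_1+b\to b+b,$$
$$\psi_2=(1_b+\alpha_2)(\tau_{s,b}+1_{c_2}):\ s+b+c_2\to b+b .$$
Over $A_1\cap A_2$, naturality and the hexagon identity give
$$\psi_1^{-1}\psi_2=(1_s+1_{c_1}+\alpha_2)\,(1_s+\tau_{s,c_1}+1_{c_2})\,(\tau_{s,s}+1_{c_1}+1_{c_2})\,(1_s+\alpha_1^{-1}+1_{c_2}).$$
By lemma 9, every factor is the sum of $1_s$ and another morphism. So $\psi_1^{-1}\psi_2=1_s+\psi$ for some $\psi:b+c_2\to c_1+b$.

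By lemma 3, $\Gamma(A)$ is the homotopy pullback of $\Gamma(A_1)$ and $\Gamma(A_2)$ over $\Gamma(A_1\cap A_2)$. Hence $\psi$ patches $c_1+b$ and $b+c_2$ into an element $c\in\Gamma(A)$, and $\psi_1,\psi_2$ patch into a path from $s+c$ to $2b$. □

Choose a finite cover of $X$ by connected open sets $U_i$, with continuous maps $\theta_i:U_i\to\mathcal R$ such that $\theta_i(x)$ sends $0$ to $x$ and $\infty$ to $x_0$. Let $\mathcal S$ be the union of the finitely many components of $\mathcal V$ containing their images. Call $f\in\mathcal V_x$ *large* if every element of $\mathcal S_x=\mathcal S\cap\mathcal V_x$ divides a multiple of $f$ in $\pi_0\mathcal V_x$.

**Lemma 11.** *There is $\beta\in\mathcal R_0$ such that, for every $N\geq1$, the component of $\mathcal V$ containing $N\beta$ consists of large trees.*

*Proof.* A morphism of complex varieties is a topological fibre bundle over a dense Zariski open subset of its target [23, Corollaire 5.1]. Choose such a subset of $X$ for the restriction of $e$ to each component of $\mathcal R$. Let $X^\circ$ be their intersection, which is dense. We claim that if a component $\mathcal W$ of $\mathcal V$ contains a large tree $f_0$ rooted in $X^\circ$, then every $f\in\mathcal W$ is large. By lemma 3 we may take $f_0$ and $f$ in $\mathcal R$.

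Suppose first that $f$ is rooted in $X^\circ$. The complement of countably many proper subvarieties of a connected complex manifold is path connected. So there is a path $f_t$ from $f_0$ to $f_1=f$ whose roots $x(t)$ lie in $X^\circ$. Over this path, $\mathcal V$ is fibre homotopy equivalent to a bundle. Given $g_1\in\mathcal S_{x(1)}$, extend it to a lift $g_t$. Write $Nf_0\simeq g_0+c_0$, and extend $c_0$ to a lift $c_t$. Then $Nf_1\simeq g_1+c_1$, so $f$ is large.

Now let the root $x$ of $f$ be arbitrary, and let $g\in\mathcal S_x$. Deform $f$, keeping $f(0)$ fixed, until $f(\infty)\in X^\circ$. Then $f(p)\in X^\circ$ for all but countably many $p$. For $p$ in a small disc about $0$, choose $g_p\in\mathcal S_{f(p)}$ continuously, with $g_0=g$. Fix $p\ne0$ in this disc with $f(p)\in X^\circ$. The sphere $f_p(z)=f(z+p)$ is large by the first case, so $Nf_p\simeq g_p+c$.

Write $f\cup_pc$ for $f$ with $c$ attached at $p$. In $\pi_0\mathcal V_x$ we have
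$$f+Nf\ \simeq\ f\cup_pNf_p\ \simeq\ f\cup_p(g_p+c)\ \simeq\ g+(f\cup_pc).$$
The first step slides the attached tree along the segment from $0$ to $p$. The last slides $g_p$ back to $0$, leaving $c$ at $p$. This proves the claim.

Finally choose $x\in X^\circ\cap U_i$ and put $\theta=\theta_i(x)$. The space $\mathcal S_x$ is equivalent to a variety, so it has finitely many components. The sum $f$ of one tree from each is large. Choose $\beta\in\mathcal R_0$ with $\beta\simeq\bar\theta\cdot f$. Sliding the root along $\bar\theta$ to the node joins $\beta$ to $\theta+f$ in $\mathcal V$. So $N\beta$ is joined to $N(\theta+f)$, which is large and rooted in $X^\circ$. □

*Proof of proposition 4.* Subdivide $K$ and $I$ so that $h$ maps each prism $\sigma\times[t_j,t_{j+1}]$ into some $U_i$. Build $K\times I$ from $K\times0$ by adding these prisms in order of $j$, and then of $\dim\sigma$. We show inductively that on the part $A$ built so far there is a lift $b\in\Gamma(A)$ whose restriction to $K\times0$ is homotopic to a multiple of the constant lift $\beta$. By lemma 11, all values of such a lift are large.

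Let $Q$ be the next prism, with $h(Q)\subset U_i$, and put $\theta=\theta_i\circ h$ on $Q$. By lemmas 10 and 9, over $Q\cap A$ we have
$$Nb\simeq2\theta+c\simeq\theta\cdot c',\qquad c'=\bar\theta\cdot c,$$
for some $N$ and $c$. Replace $b$ by $Nb$, and use lemma 3 to deform it on $A$ until it equals $\theta\cdot c'$ on $Q\cap A$. The map $c'$ takes values in the single fibre $\mathcal V_{x_0}$, and $Q\cap A$ is a retract of $Q$. So $c'$ extends over $Q$, and $\theta\cdot c'$ extends $b$.

When all prisms have been added, pass from $\mathcal V$ to $\mathcal R$ by lemma 3. Since $Rat_N$ is connected, $N\beta\simeq\beta(t^N)$. One more homotopy extension gives the required value on $K\times0$. □

## 4. Grafting

We first construct holomorphic charts that vary smoothly with their centre. Let $Y$ be a complex manifold, and let $b$ range over a relatively compact open subset. There are holomorphic maps $\ell_b$ from a neighbourhood of $b$ to $T_bY$, smooth in $b$, with $\ell_b(b)=0$ and with derivative the identity at $b$. Indeed these conditions are convex, so local choices can be patched by a partition of unity in $b$. The $\ell_b$ are invertible on neighbourhoods of uniform size.

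**Lemma 12.** *Let $\pi:Y\to Z$ be a holomorphic submersion. For $b$ as above there are holomorphic submersions $\sigma_b$ to $Y$, defined on neighbourhoods of $(\pi(b),0)\in Z\times\mathbb C^q$ of uniform size and smooth in $b$, with $\pi\sigma_b(v,\zeta)=v$ and $\sigma_b(\pi(b),0)=b$.*

*Proof.* Let $P_b$ be orthogonal projection onto $\ker d\pi_b$ for a Hermitian metric. Invert the local biholomorphism $(\pi,P_b\ell_b)$, and compose with a smooth family of linear surjections $\mathbb C^q\to\ker d\pi_b$. □

Let $w$ be a coordinate on $\mathbb P^1$, and put $D=\{|w|\le3\}$. Let $B$ be a ball about $0$ in some $\mathbb C^q$, with coordinate $\xi$. Subscripts denote derivatives. In particular $\Psi_{\bar w}$ is the tangent vector with components $\partial\Psi^i/\partial\bar w$ in holomorphic coordinates on $X$. The next definition adapts Gromov's sprays [13].

**Definition 3.** A *spray* with *core* $u=\Psi(\cdot,0)$ is a smooth map $\Psi:\mathbb P^1\times B\to X$, holomorphic in $\xi$, such that:

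1. $\Psi$ is holomorphic where $|w|>1$, and $\Psi(\infty,\xi)$ is independent of $\xi$;
2. $\Psi_\xi(w,0)$ is surjective for $w\in D$;
3. $u_{\bar w}(0)=0$.

In a *family* of sprays over a finite polyhedron $K$, the restrictions to $D\times B$ are required to vary continuously with all derivatives. We omit the parameter $k\in K$ from the notation.

**Lemma 13.** *Let $\Psi$ be a family of sprays, and let $b:K\times D\to\mathcal R$ be continuous with $b(w)(0)=u(w)$. After adding to $\xi$ variables on which $\Psi$ does not depend, and shrinking $B$, there are $\delta>0$ and a family of smooth maps $\Phi:D\times\bar B\times\mathbb P^1\to X$ with the following properties. The map $\Phi(w,\xi,t)$ is holomorphic in $(\xi,t)$, its derivative $\Phi_\xi$ is everywhere surjective, and*

(4.1) $$\Phi(w,\xi,0)=\Psi(w,\xi),\qquad\Phi_t(w,\xi,0)=\delta\,\Psi_{\bar w}(w,\xi),\qquad\Phi(0,0,t)=b(0)(t^2).$$

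*Proof.* The spheres $t\mapsto b(w)(t^2)$ have zero derivative at $0$, and the pullback of $TX$ to each has summands of degree at least two. Approximate them by a family $\tilde b(w)$ that is smooth in $w$ and unchanged at $w=0$. To do so, embed the relevant components of $\mathcal R$ in a Euclidean space, convolve in $w$, correct by a constant, and retract.

Apply lemma 12 to the submersion $\mathcal R\to TX$, $f\mapsto f'(0)$, and put
$$\Phi(w,\xi,\zeta,t)=\sigma_{\tilde b(w)}\big(\delta\Psi_{\bar w}(w,\xi),\zeta\big)(t).$$
This is defined if the approximation is close and $\delta,\xi,\zeta$ are small. It is holomorphic in $(\xi,\zeta,t)$ and satisfies (4.1).

At $t=0$ the derivative in $\xi$ is onto, by condition 2. The derivatives in $\zeta$ give all sections of the pulled back tangent bundle that vanish to second order at $0$. These generate the bundle at every $t\ne0$, because its summands still have degree at least two. Now rename $(\xi,\zeta)$ as $\xi$. □

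Fix a constant $C_0$. Call a continuous map $g:D\to\mathbb P^1$ *admissible* for a given spray if:

- it vanishes at $0$ and near $\partial D$;
- away from finitely many poles it is smooth, with $|g_{\bar w}|\le C_0$;
- either $g_{\bar w}=-1/\delta$ on $|w|\le1$, or the spray is holomorphic.

Put $\|g\|=\|\min(1,|g|)\|_{L^4(D)}$.

**Lemma 14.** *There are $\epsilon,C>0$, uniform over $K$, with the following property. Each admissible $g$ with $\|g\|\le\epsilon$ determines a continuous map $\xi:\mathbb P^1\to \bar B$, with $\xi(0)=0$ and $\sup|\xi|\le C\|g\|$, such that*

(4.2) $$f(w)=\begin{cases}\Phi(w,\xi(w),g(w)),&w\in D,\\ \Psi(w,\xi(w)),&w\notin D\end{cases}$$

*is a very free sphere. It agrees with $u$ at $w=0$ and $w=\infty$. The map $\xi$ depends continuously on $k\in K$, $g\in C^0(D,\mathbb P^1)$ and $g_{\bar w}\in L^\infty(D)$.*

*Proof.* Let $R=\Phi_\xi^*(\Phi_\xi\Phi_\xi^*)^{-1}$, a right inverse of $\Phi_\xi$. The vector field $\partial/\partial t$ is smooth on all of $\mathbb P^1$. So $U=R\Phi_{\bar w}$ and $V=R\Phi_t$ are smooth $\mathbb C^q$-valued functions on the compact set $D\times\bar B\times\mathbb P^1$. For $w\in D$ put
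$$a(w,\xi)=U(w,\xi,g(w))+g_{\bar w}(w)\,V(w,\xi,g(w)).$$
By (4.1) and admissibility,
$$U(w,\xi,0)+g_{\bar w}V(w,\xi,0)=(1+\delta g_{\bar w})R\Psi_{\bar w}=0$$
for all $\xi$. The mean value theorem in $t$ therefore gives

(4.3) $$|a|+|d_\xi a|\le C_1\min(1,|g(w)|),$$

with $C_1$ depending only on $\Phi$ and $C_0$.

Consider the normalized Cauchy transform
$$T\eta(w)=\frac1\pi\int_D\eta(v)\Big(\frac1{w-v}+\frac1v\Big)\,dA(v).$$
It is bounded from $L^4(D)$ to $C^0(\mathbb P^1)$. The function $T\eta$ vanishes at $0$, lies in $W^{1,4}_{loc}$, is holomorphic outside $D$, and satisfies $(T\eta)_{\bar w}=\eta$ on $D$. By (4.3), for small $\epsilon$ and small $\xi_0\in\mathbb C^q$, the map
$$\xi\mapsto\xi_0-T\big(a(\cdot,\xi(\cdot))\big)$$
is a contraction of $C^0(\mathbb P^1,\bar B)$ with constant $1/2$. Let $\xi$ be its fixed point for $\xi_0=0$. The stated bound and continuity follow.

On $D$, away from the poles of $g$, the chain rule gives
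$$f_{\bar w}=\Phi_{\bar w}+\Phi_tg_{\bar w}+\Phi_\xi\xi_{\bar w}=\Phi_\xi(a+\xi_{\bar w})=0 .$$
The two formulas in (4.2) agree near $\partial D$, and $f$ is holomorphic there and outside $D$. Since $f$ is continuous, the poles of $g$ are removable singularities.

Now let $\xi_0$ vary. The fixed points give spheres $f_{\xi_0}$, uniformly Lipschitz in $\xi_0$, with $f_{\xi_0}(0)=\Psi(0,\xi_0)$ and $f_{\xi_0}(\infty)=u(\infty)$. By Montel's theorem, difference quotients have subsequences converging to holomorphic sections of $f^*TX$. These sections vanish at $\infty$, and by condition 2 their values at $0$ are arbitrary. So every summand of $f^*TX$ has positive degree. □

It remains to find an admissible $g$ with $\|g\|$ small. Let $\varphi$ be a smooth odd function, equal to $\bar w$ on $|w|\le1$ and compactly supported in $|w|<2$. Let $\chi$ be a cutoff function, equal to $1$ on $|w|\le2$ and to $0$ near $\partial D$. Take Riemann sums for the Cauchy–Pompeiu formula:
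$$r_n(w)=\frac1{\pi n^2}\sum_{v\in\frac1n(\mathbb Z[i]+\frac12)}\frac{\varphi_{\bar w}(v)}{w-v}.$$
These are odd rational functions vanishing at $0$ and $\infty$. They converge to $\varphi$ uniformly on $|w|\ge2$. They also converge in $L^1(D)$, because $v\mapsto1/(w-v)$ is continuous as a map to $L^1(D)$. Put

(4.4) $$g=(\chi r_n-\varphi)/\delta .$$

Away from the poles, $g_{\bar w}=(\chi_{\bar w}r_n-\varphi_{\bar w})/\delta$. This equals $-1/\delta$ on $|w|\le1$, and is bounded by a constant $C_0$ independent of $n$. Moreover $\|g\|\to0$ as $n\to\infty$.

Fix $n$ so large that $\|g\|\le\epsilon$ and $r=r_n$ is nonconstant. We call the resulting spheres (4.2) the *grafts* of $(\Psi,b)$. All auxiliary choices are made once for the whole family, so parameters with the same $\Psi$ and $b$ have the same graft.

## 5. Proof of propositions 5, 6 and 7

For propositions 5 and 6 we take $w=z$, and use sprays whose cores satisfy $u(0)=x_0$. Applying proposition 4 in polar coordinates on $D$ gives a lift $b$ of $u|_D$ with $b(0)(t)=\beta(t^N)$. Thus $\Phi(0,0,t)=\beta(t^{2N})$.

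We shall move the grafted spheres to the base point by deforming the function (4.4). Choose a small $s_0>0$ and put $\tilde r=s_0r/\delta$. With $s$ decreasing in each case, follow in turn the three paths

(5.1) $$s\,g\quad(s_0\le s\le 1),\qquad s_0(\chi r-s\varphi)/\delta\quad(0\le s\le1),\qquad\chi(z)\,\tilde r(z/s)\quad(0<s\le1).$$

If $s_0$ is small, all these functions satisfy the bounds $C_0$ and $\epsilon$. For the third path this follows from
$$\int_{\mathbb C}\min(1,|\tilde r(z/s)|)^4\,dA=s^2\int_{\mathbb C}\min(1,|\tilde r|)^4\,dA,$$
which also shows that $\|\cdot\|$ tends to zero along it. Put $m=N\deg r$, so that $\beta\circ\tilde r^{2N}\simeq\gamma^m$ by (2.1).

To construct sprays, take charts $\ell_c$ on $X$ as in section 4 and a smooth family of linear surjections $\lambda_c:\mathbb C^q\to T_cX$. For $x$ near $c$ put
$$\mu_c(x,\xi)=\ell_c^{-1}(\ell_c(x)+\lambda_c\xi).$$
Choose smooth functions $\nu_1,\nu_2$ on $\mathbb C$ with no common zero, equal to $1/z$ and $0$ respectively for $|z|\ge1$.

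*Proof of proposition 5.* Represent $u$ by a family of smooth maps $\mathbb P^1\to X$, equal to $x_0$ near $0$ and to $y$ on $|z|\ge1$. Then
$$\Psi(z,\xi_1,\xi_2)=\mu_{u(z)}\big(u(z),\,\nu_1(z)\xi_1+\nu_2(z)\xi_2\big)$$
is a family of sprays. Its grafts form a lift $f:K\to\mathcal R_0$ of $y$.

We deform $f$ through continuous maps. In (4.2), first scale $\xi$ to zero. Then move $g$ along (5.1), keeping $\xi=0$. The values at $0$ and $\infty$ do not change. For small $s$ on the third path, the resulting map is uniformly close to a parametrization of $(\beta\circ\tilde r^{2N})*u$. Hence $f=\gamma^m*u$ in $[K,\mathcal M]_y$. □

*Proof of proposition 6.* By lemma 3 we may take $f_0,f_1:K\to\mathcal R_0$. Let $u_\kappa$, $\kappa\in I$, be a homotopy between them with values $x_0$ at $0$ and $y$ at $\infty$. We may assume that it is smooth in $z$, stationary near $\kappa=0,1$, and holomorphic in fixed neighbourhoods of $0$ and $\infty$. To arrange this, first precompose each $f_i$ with a homotopy of self-maps of $\mathbb P^1$ that shrinks those neighbourhoods linearly to points. Then join the results through smooth maps that are constant near $0$ and $\infty$.

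After a dilation of $z$, each $u_\kappa$ is holomorphic on $|z|\ge1/2$, and as close to $y$ there as we wish. Choose a family of smooth maps $c_\kappa$, uniformly close to $u_\kappa$ and equal to $y$ on $|z|\ge1$.

Lemma 12, applied to evaluation at $\infty$ on $\mathcal R$, gives holomorphic sprays $\sigma_{f_i}(y,\xi)(z)$ with cores $f_i$. Condition 2 holds because $f_i$ is very free. Let $\rho(\kappa)$ be a cutoff equal to $1$ at $\kappa=0,1$ and supported where $u_\kappa$ is stationary. Put $\Psi^0_\kappa(z,\xi)=\sigma_{f_i}(y,\rho(\kappa)\xi)(z)$ on the stationary interval containing $i$, and $\Psi^0_\kappa(z,\xi)=u_\kappa(z)$ elsewhere. Then
$$\Psi_\kappa(z,\xi,\xi_1,\xi_2)=\mu_{c_\kappa(z)}\Big(\Psi^0_\kappa(z,\xi),\ \kappa(1-\kappa)\big(\nu_1(z)\xi_1+\nu_2(z)\xi_2\big)\Big)$$
is a family of sprays over $K\times I$, holomorphic for $\kappa=0,1$. Its grafts $F_\kappa$ form a homotopy of lifts of $y$ to $\mathcal R_0$.

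For $\kappa=i\in\{0,1\}$, all the functions (5.1) are admissible. So lemma 14 deforms $F_i$ through very free spheres with the same ends. Let $F_{i,s}$ be the spheres along the third path. As $s\to0$, the correction $\xi$ tends uniformly to zero. By (4.2),
$$F_{i,s}(sz)\to\beta(\tilde r(z)^{2N})\ \text{ on }\mathbb C,\qquad F_{i,s}(z)\to f_i(z)\ \text{ on }\mathbb P^1\setminus0,$$
uniformly on compact sets, and the neck between the two scales shrinks to $x_0$. All this is uniform over $K$. So the deformation extends continuously to $s=0$, with value the regular chain $(\beta\circ\tilde r^{2N})*f_i$. Therefore
$$\gamma^m*f_0=F_0=F_1=\gamma^m*f_1\quad\text{in }[K,Reg]_y .\qquad\square$$

To prove proposition 7 we slide a graft along the chain. The spray must then vary well as the graft passes a node, and as nodes form within the family.

**Lemma 15.** *Let $K$ be connected, let $c:K\to\overline{Hol}$ be a family of chains of area $A$, and let $0<\tau_1<A$ be a non-integer. There is a very free sphere $G$ from $x_0$ to $x_0$, independent of $k\in K$, such that $G*c$ is homotopic with fixed ends to a family $\tilde c$ of the following form. Each chain of $\tilde c$ is obtained from the corresponding chain of $c$ by replacing the sphere at level $\tau_1$ with a very free sphere.*

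*Proof.* Embed $X$ in a projective space, and let $d$ be the common degree of the chains. For $\tau\in[0,\tau_1]$ write
$$c=c'*u*c'',$$
where $u$ is the sphere at level $\tau$, parametrized so that this level is $|z|=1$. If $\tau$ is $0$ or a break, $u$ is a constant sphere inserted there. The restriction of $u$ to $\mathbb C^*$ varies continuously with $(k,\tau)$, uniformly on compact sets.

Write $u=[p_0]$, with $p_0$ a vector of coprime polynomials, and put $p=z^{\deg c'}p_0$. This has degree at most $d$ and is defined up to a scalar. It is Givental's polynomial map [10].

The class $[p]$ is continuous in $(k,\tau)$. Indeed, along a sequence $(k_i,\tau_i)\to(k,\tau)$, any limit of the corresponding classes $[p^{(i)}]$ has the form $[hp_0]$ for a nonzero polynomial $h$. Take a hyperplane $L=0$ missing the nodes and ends of the limiting chain. For generic $\rho$, the number of zeros of $L(p^{(i)})$ in $|z|<\rho$ is the intersection number of the hyperplane with the part of the $i$th chain preceding the circle $|z|=\rho$. For large $i$ this equals the same number for the limiting chain. By Hurwitz's theorem, $h$ has exactly $\deg c'$ zeros in each such disc. So $h$ is a scalar multiple of $z^{\deg c'}$.

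The map $(k,\tau)\mapsto u(1)$ equals $x_0$ at $\tau=0$. Lift it to a continuous unit vector, constant at $\tau=0$, and normalize $p$ so that $p(1)$ is this vector. Then $p$ is continuous in $(k,\tau)$, it is independent of $k$ at $\tau=0$, and $|p(z)|\le C(1+|z|)^d$.

Let $\hat X$ be the affine cone over $X$ with its vertex removed. By Serre's theorem, for large $l$ its tangent bundle is spanned by holomorphic vector fields $V_1,\dots,V_q$ with $V_i(\lambda v)=\lambda^{l+1}V_i(v)$. Let $S(v,\xi)\in X$ be the image of the point reached from $v$ by following their flows in turn, for the complex times given by the coordinates of $\xi$. By homogeneity and compactness, $S$ is defined when $|\xi||v|^l$ is small, and
$$\operatorname{dist}(S(v,\xi),[v])\le C|\xi||v|^l .$$

Choose smooth functions $\eta_1,\eta_2$ on $\mathbb C$ with no common zero in $\mathbb C^*$, equal to $z/(z-1)^{ld+2}$ and $0$ respectively for $|z-1|\ge1/4$. For $\xi=(\xi_1,\xi_2)\in\mathbb C^q\times\mathbb C^q$ put
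$$\Psi(z,\xi)=S\big(p(z),\,\eta_1(z)\xi_1+\eta_2(z)\xi_2\big).$$
This is defined for $z\in\mathbb C^*$ and $\xi$ in a ball independent of $(k,\tau)$. It satisfies the uniform estimate

(5.2) $$\operatorname{dist}(\Psi(z,\xi),u(z))\le C\min(|z|,|z|^{-1}).$$

So it extends holomorphically over $z=0,\infty$, with values $u(0),u(\infty)$. In the coordinate $w=4(z-1)$, the disc $D$ lies in $\mathbb C^*$, and $\Psi$ is a family of sprays over $K\times[0,\tau_1]$.

Proposition 4, with $\tau$ as homotopy parameter and $K\times D$ as polyhedron, gives a lift $b$ of $u|_D$ that is constant at $\tau=0$. Let $f$ be the graft of $(\Psi,b)$. It has the same ends as $u$, so $c'*f*c''$ is a chain.

This chain is continuous in $(k,\tau)$. On compact subsets of $\mathbb C^*$, continuity of $f$ follows from lemma 14. Near $0$ and $\infty$, (5.2) shows that $f$ is uniformly close to $u$. Hence the spheres that break off from $f$ there are exactly those that break off from $u$, and the necks shrink to the same points.

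At $\tau=0$ the chain $c'$ is empty and $(\Psi,b)$ is independent of $k$. So the family there is $G*c$ for a single very free sphere $G$. At $\tau=\tau_1$ it is the required $\tilde c$. □

*Proof of proposition 7.* We may assume that $K$ is connected and that the common area $A$ is positive. Suppose $a\ge1$ is an integer such that, in every chain of the family, all spheres that are not very free lie within the levels $[0,a]$. This holds initially with $a=A$.

Apply lemma 15 with $\tau_1=a-\frac12$. In $\tilde c$, the new sphere and all later spheres are very free. The earlier ones have total area at most $a-1$, because areas are integers. So $a$ decreases by one. After $A$ steps we have a regular chain $G$ from $x_0$ to $x_0$, independent of $k$, such that $G*c$ comes from $[K,Reg]_y$.

It remains to replace $G$ by a power of $\gamma$. Apply proposition 5, over a point, to the reverse of the Moore path $G$. It gives a regular chain $G'$ from $x_0$ to $x_0$ such that $G'*G$ is homotopic to some $\gamma^n$ in the fibre of $\mathcal M$. By proposition 6, for some $n'$ the chain $\gamma^{n'}*G'*G$ is joined to $\gamma^{n+n'}$ through regular chains from $x_0$ to $x_0$. Hence
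$$\gamma^{n+n'}*c=\gamma^{n'}*G'*(G*c)\quad\text{in }[K,\overline{Hol}]_y,$$
and the right side comes from $[K,Reg]_y$. This proves the proposition, and with it theorems 1 and 2. □

## References

[1] C. Boyer, J. Hurtubise, B. Mann and R. J. Milgram, *The topology of the space of rational maps into generalized flag manifolds*, Acta Math. 173 (1994).

[2] C. Boyer, J. Hurtubise and R. J. Milgram, *Stability theorems for spaces of rational curves*, Internat. J. Math. 12 (2001).

[3] T. Browning and W. Sawin, *A geometric version of the circle method*, Ann. of Math. 191 (2020).

[4] R. L. Cohen, J. D. S. Jones and G. B. Segal, *Stability for holomorphic spheres and Morse theory*, arXiv:math/9904185.

[5] R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, *Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces*, preprint, 2025.

[6] R. Das and P. Tosteson, *Homology of spaces of curves on blowups*, preprint, 2024.

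[7] S. K. Donaldson, *The approximation of instantons*, Geom. Funct. Anal. 3 (1993).

[8] Y.-H. Du, B. Guo and S.-Y. Xie, *Algebraic approximation and Oka maps for rationally connected fibrations*, arXiv:2609.11883.

[9] W. Fulton and R. Pandharipande, *Notes on stable maps and quantum cohomology*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

[10] A. Givental, *Equivariant Gromov–Witten invariants*, Internat. Math. Res. Notices (1996).

[11] A. Gournay, *A Runge approximation theorem for pseudo-holomorphic maps*, Geom. Funct. Anal. 22 (2012).

[12] J. Gravesen, *On the topology of spaces of holomorphic maps*, Acta Math. 162 (1989).

[13] M. Gromov, *Oka's principle for holomorphic sections of elliptic bundles*, J. Amer. Math. Soc. 2 (1989).

[14] M. Guest, *The topology of the space of rational curves on a toric variety*, Acta Math. 174 (1995).

[15] W. Hu and P. Wu, *One-cycles on rationally connected varieties*, arXiv:2612.01264.

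[16] T. Kimura, J. Stasheff and A. Voronov, *On operad structures of moduli spaces and string theory*, Comm. Math. Phys. 171 (1995).

[17] F. Kirwan, *On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles*, Ark. Mat. 24 (1986).

[18] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.

[19] G. Segal, *Categories and cohomology theories*, Topology 13 (1974).

[20] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).

[21] S. Tanimoto, *Homological sieve and Manin's conjecture*, arXiv:2605.09896.

[22] C. H. Taubes, *The stable topology of self-dual moduli spaces*, J. Differential Geom. 29 (1989).

[23] J.-L. Verdier, *Stratifications de Whitney et théorème de Bertini–Sard*, Invent. Math. 36 (1976).

[24] *The integral Hodge conjecture for one-cycles on rationally connected varieties*, arXiv:2612.11775.

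[25] *The integral Lawson cycle map for one-cycles on rational connected varieties*, arXiv:2612.14622.
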